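\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=25mm,right=25mm,top=20mm,bottom=20mm,includefoot,includehead]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theo*}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\brk}{\underline{\mathbf{rk}}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Osc}{\mathrm{Osc}}
\newcommand{\cS}{\mathcal{S}}

\title[A superpolynomial gap at minimal border rank]{A superpolynomial gap in the minimal border rank Comon's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

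\begin{document}

\begin{abstract}
The \emph{border Comon's conjecture} predicts that the border rank of a symmetric tensor equals its symmetric border rank. We show that the ratio of these two ranks is not bounded by any polynomial in the order, even for tensors of minimal border rank. For all large $d$ and all $n\geq n_0(d)$, there is a concise symmetric tensor in $(\CC^n)^{\otimes d}$ of border rank $n$ and symmetric border rank at least $2^{\sqrt d/700}n$. We also prove that every concise tensor of border rank $r$ is a direct summand, with symmetric complement, of a minimal border rank tensor of dimension $O(d^3r)$. The proofs use osculating spaces of secant varieties, rectangular matrix multiplication and degenerations of group algebras.
\end{abstract}

\maketitle

\section{Introduction}

A symmetric tensor $F\in(\CC^n)^{\otimes d}$ has a border rank $\brk(F)$, defined by the secant varieties of the Segre variety. Its polynomial $p_F$ has a symmetric border rank $\brk_S(p_F)$, defined by those of the Veronese variety. A product of $d$ linear forms is a sum of $2^{d-1}$ powers, so
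\begin{equation}\label{eq:polar}
\brk(F)\leq \brk_S(p_F)\leq 2^{d-1}\brk(F).
\end{equation}
The position of $\brk_S(p_F)$ in this interval measures how much is lost when a form is studied through the equations that hold for arbitrary tensors.

For ordinary ranks, equality on the left is Comon's conjecture \cite{CGLM08}. Shitov introduced a method for refuting it \cite{Shi18,Dra24}. With this method Lovitz \cite{Lov26} found a cubic of rank $55$ and symmetric rank $56$; his paper also surveys the earlier counterexamples. Li \cite{Li26} then showed that the difference can exceed one. These results do not address border ranks.

Equality on the left of \eqref{eq:polar} is the \emph{border Comon's conjecture}, studied for instance in \cite{BGL13,Fri16}. Ma\'ndziuk and Ventura singled out the following case.

\begin{conj}[\textbf{Minimal border rank Comon's conjecture}, {\cite[Conjecture 1.1]{MV24}}]\label{conj}
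If a concise symmetric tensor $F\in(\CC^n)^{\otimes d}$ has $\brk(F)=n$, then $\brk_S(p_F)=n$.
\end{conj}

Using border apolarity \cite{BB21}, they proved it for $n\leq d+1$, for tame tensors and for sharp tensors. Outside these classes one may ask for less than equality: for example, that the two ranks agree up to an absolute constant, or up to a power of $d$. The standard lower bound methods are compatible with a factor $d+1$; see Remark \ref{rem:barrier}.

\subsection{Results}
Our main result rules out all these weaker statements.

\begin{theo*}[Theorem \ref{thm:main}]
For every sufficiently large $d$ and every $n\geq n_0(d)$, there is a concise symmetric tensor $F\in(\CC^n)^{\otimes d}$ with
\[
\brk(F)=n\qquad\text{and}\qquad \brk_S(p_F)\geq 2^{\sqrt d/700}\,n .
\]
\end{theo*}

The passage to minimal border rank rests on a second result, which holds in every order $d\geq3$.

\begin{theo*}[Theorem \ref{thm:summand}]
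Let $d\geq 3$ and $n,r\geq1$. There is a concise symmetric tensor $G\in(\CC^N)^{\otimes d}$ with $n+N\leq 2d^2(r+20dn)$ such that $\brk(T\oplus G)\leq n+N$ for every $T\in(\CC^n)^{\otimes d}$ of border rank at most $r$.
\end{theo*}

Buczy\'nski observed that every tensor of border rank $r$ is a restriction of a minimal border rank tensor of dimension $r$, and Jagie{\l}{\l}a and Jelisiejew \cite{JJ26} developed this into a general theory. Their construction treats the factors one at a time and need not preserve symmetry. Ours preserves it, at the cost of a factor $O(d^3)$.

\medskip
\noindent\textbf{Outline of the proof of Theorem \ref{thm:main}.}
We work with a family of forms depending multilinearly on $m$ parameters $T_1,\ldots,T_m$. Each $T_s$ has $k$ components. The degree $d$ is comparable to $km$.

For the lower bound, we differentiate once with respect to each parameter. If the whole family lies in a secant variety, these derivatives lie in a limit of its osculating spaces. We multiply them by a suitable space of polynomials and count dimensions. This shows that symmetric decompositions need $(k/3300)^mE$ terms, for an explicit number $E$.

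For the upper bound, we give each of the $d$ tensor factors a different linear combination of the components of a parameter. Any $k$ such combinations determine all components. A symmetric decomposition cannot distribute the parameters in this way. The coefficients that recover the components are complicated, but rectangular matrix multiplication supplies them at small cost. We obtain a border decomposition with $d(11m)^mE$ terms.

When $k$ is a large multiple of $m$, the ratio of these bounds is exponential in $m$, and $m$ is comparable to $\sqrt d$. This ratio outweighs the polynomial loss in Theorem \ref{thm:summand}.

\medskip
The constants are not optimized, and the argument gives no gap for small $d$. The tensors come from general members of an explicit family. We do not know whether $\sqrt d$ can be replaced by a constant multiple of $d$.

\medskip
\noindent\textbf{Organization of the paper.}
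Definitions and the family of forms are in \S\ref{sec:prelim}. The lower bound is proved in \S\ref{sec:lower} and the upper bound in \S\ref{sec:upper}. Theorem \ref{thm:summand} is proved in \S\ref{sec:summand}, independently of these two sections. We combine the results in \S\ref{sec:main}.

\section{Preliminaries}\label{sec:prelim}

Write $[n]=\{1,\ldots,n\}$. We regard tensors as multilinear forms on finite-dimensional complex vector spaces. A symmetric tensor $F$ on $U$ corresponds to the form $p_F(u)=F(u,\ldots,u)$.

\begin{definition}[\textbf{Border ranks}]
The \emph{border rank} $\brk(T)$ is the least $r$ such that $T$ is a limit of sums of $r$ decomposable tensors. The \emph{symmetric border rank} $\brk_S(p)$ of a form of degree $d$ is the least $r$ such that $p$ is a limit of sums of $r$ $d$-th powers of linear forms.
\end{definition}

\begin{definition}[\textbf{Degenerations}]
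A \emph{restriction} of $T$ is a tensor $T(\varphi_1u_1,\ldots,\varphi_du_d)$, where the $\varphi_j$ are linear maps. A \emph{degeneration} of $T$ is a limit of restrictions.
\end{definition}

Border rank is lower semicontinuous, subadditive and submultiplicative under Kronecker products. It does not increase under degeneration. Symmetric border rank is lower semicontinuous and subadditive, and it does not increase under linear substitutions.

\begin{definition}[\textbf{Conciseness}]
A tensor on $\CC^n$ is \emph{concise} if contraction with a nonzero vector, in any factor, never gives zero. For a symmetric tensor $F$, this means that the first partial derivatives of $p_F$ are linearly independent. A concise tensor has border rank at least $n$, and has \emph{minimal border rank} if equality holds.
\end{definition}

\begin{lemma}\label{lem:diff}
Let $T(t_1,\ldots,t_e)$ be a polynomial family of decomposable tensors, or of $d$-th powers of linear forms. The coefficient of $t_1\cdots t_e$ has border rank, respectively symmetric border rank, at most $2^e$.
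\end{lemma}
\begin{proof}
This coefficient is $\lim_{\varepsilon\to0}\varepsilon^{-e}\sum_{t\in\{0,1\}^e}(-1)^{e-t_1-\cdots-t_e}T(\varepsilon t)$.
\end{proof}

Let $M_{\langle a,b,c\rangle}$ be the tensor of multiplication of an $a\times b$ matrix by a $b\times c$ matrix. We use one case of Sch\"onhage's direct sum inequality.

\begin{theorem}[\cite{Sch81}]\label{thm:sch}
$\brk(M_{\langle3,1,3\rangle}\oplus M_{\langle1,4,1\rangle})\leq10$.
\end{theorem}

\subsection{Notation}\label{sec:notation}
The following notation is used in \S\ref{sec:lower}, \S\ref{sec:upper} and \S\ref{sec:main}. Fix integers
\[
m\geq1,\qquad k=10^5m,\qquad 4k\leq D_1,\ldots,D_m\leq5k,\qquad d=1+\sum_{s=1}^m(D_s-k).
\]
Let $b,w$ be positive integers and let $W=W_1\oplus\cdots\oplus W_{10k}$, with $\dim W_a=w$ for all $a$. Then $\Sym\,W$ is $\ZZ^{10k}$-graded. Its components of squarefree multidegree are the spaces $W_J=\bigotimes_{a\in J}W_a$, for $J\subseteq[10k]$. Let $L_s\subset(\Sym^{D_s}W)^*$ consist of the functionals vanishing on all other components. Thus $\dim L_s=\binom{10k}{D_s}w^{D_s}$. Put
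\[
U=(\CC^k\otimes\CC^b)^{\otimes m}\oplus(\Sym^2W\oplus W)^{\oplus m},
\]
and write its elements as $u=(z,y_1,x_1,\ldots,y_m,x_m)$.

\begin{definition}[\textbf{The family} $F_{\mathbf T}$]
For $\mathbf T=(T_1,\ldots,T_m)$ with $T_s\in(\CC^k\otimes\CC^b)^*\otimes L_s$, let $F_{\mathbf T}$ be the symmetric tensor of the degree $d$ form
\[
p_{\mathbf T}(u)=\Big\langle T_1\otimes\cdots\otimes T_m,\ z\otimes y_1^kx_1^{D_1-2k}\otimes\cdots\otimes y_m^kx_m^{D_m-2k}\Big\rangle .
\]
Here $y_s^kx_s^{D_s-2k}$ is computed in $\Sym\,W$, and $T_s$ is paired with this element and with the $s$-th factor of $z$.
\end{definition}

Both bounds will be expressed in terms of
\[
E=\prod_{s=1}^m b\binom{10k}{D_s}w^{D_s-2}.
\]

\section{A lower bound from osculating spaces}\label{sec:lower}

We combine two known ideas: osculating spaces of secant varieties \cite{BBCF04}, and Kayal's shifted partial derivatives \cite{Kay12}. Our derivatives are taken with respect to the parameters of a family.

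\begin{definition}[\textbf{Osculating spaces}]
For a holomorphic map $f$ to a vector space, $\Osc^m(f,t)$ is the span of the partial derivatives of $f$ of order at most $m$ at the point $t$.
\end{definition}

For subspaces $A,B$ of a polynomial ring, $A\cdot B$ is the span of the products of their elements.

\begin{lemma}\label{lem:osc}
Let $A,V$ be finite-dimensional subspaces of a polynomial ring. Let $f\colon\CC^q\to V$ and $g\colon\CC^{q'}\to V$ be polynomial maps, such that the image of $f$ lies in the closure $X$ of the image of $g$. If $\dim A\cdot\Osc^m(g,t')\leq B$ for all $t'$, then $\dim A\cdot\Osc^m(f,t_0)\leq B$ for some $t_0$.
\end{lemma}
\begin{proof}
Let $\pi\colon\widetilde X\to X$ be a resolution of singularities. The projection $\CC^q\times_X\widetilde X\to\CC^q$ is surjective. By generic smoothness, applied to a reduced irreducible component that dominates $\CC^q$, it has a holomorphic section near some point $t_0$. Hence $f=\pi\circ\widetilde f$ near $t_0$, with $\widetilde f$ holomorphic.

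Again by generic smoothness, $g$ is a surjective submersion over a smooth dense Zariski open set $X^\circ\subseteq X$. In a chart around $\widetilde f(t_0)$, choose vectors $\varepsilon_i\to0$ with $\pi(\widetilde f(t_0)+\varepsilon_i)\in X^\circ$. The map $f_i=\pi\circ(\widetilde f+\varepsilon_i)$ factors holomorphically through $g$ near $t_0$. The chain rule gives $\dim A\cdot\Osc^m(f_i,t_0)\leq B$. The derivatives of $f_i$ at $t_0$ converge to those of $f$, and matrix rank is lower semicontinuous.
\end{proof}

In the next lemma $x$ and $y$ denote a single pair of arguments. Choose a basis $(e_i)$ of $W$, and write $x=\sum x_ie_i$ and $y=\sum_{i,j}y_{ij}e_ie_j$ with $y_{ij}=y_{ji}$. Let
\[
\Delta=\sum_{i,j}y_{ij}\frac{\partial^2}{\partial x_i\partial x_j}.
\]
Identify $T\in(\Sym^DW)^*$ with the polynomial $T(x^D)\in\CC[x]_D$. Then $\Delta^kT$ equals $T(y^kx^{D-2k})$ multiplied by $D!/(D-2k)!$. Set $\mu=k^2/8$.

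\begin{lemma}\label{lem:shift}
For $w$ large, there is a subspace $\cS\subseteq\CC[y]_\mu$ with $\dim\cS\geq\frac12\dim\CC[y]_\mu$ such that $\Delta^k$ is injective on $\cS\otimes\CC[x]_D$ for all $D\geq4k$.
\end{lemma}
\begin{proof}
Put $V=W^*$. The operator $\Delta$ is $\mathrm{GL}(V)$-equivariant. The module $\CC[y]_\mu=\Sym^\mu(\Sym^2V)$ is the direct sum of the Schur modules $S_\lambda V$ over the partitions $\lambda$ of $2\mu$ with even parts, each taken once. By Pieri's rule, $S_\lambda V\otimes\Sym^DV$ is the sum of the $S_\nu V$ with $\nu$ obtained from $\lambda$ by adding $D$ boxes in distinct columns. See \cite[Chapter I]{Mac95} for both facts. Let $\cS$ be the sum of the $S_\lambda V\subseteq\CC[y]_\mu$ with $\lambda_1<2k$.

Suppose that $\lambda$ has even parts and $\lambda_1\geq2k$. Its columns come in pairs of equal length. Removing one box from each of the last $2k$ columns therefore leaves a partition with even parts. So $S_\lambda V$ occurs in $\CC[y]_{\mu-k}\otimes\Sym^{2k}V$, and the dimension of this module bounds the codimension of $\cS$. As $w\to\infty$,
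\[
\frac{\dim(\CC[y]_{\mu-k}\otimes\Sym^{2k}V)}{\dim\CC[y]_\mu}\longrightarrow\frac{2^k\mu!}{(\mu-k)!\,(2k)!}\leq\frac{(2\mu)^k}{(2k)!}\leq\Big(\frac{\mathrm e^2}{16}\Big)^k<\frac12 .
\]

Suppose that $\Delta^k$ has a nonzero kernel on $\cS\otimes\CC[x]_D$. Take a highest weight vector $H$ of the kernel, of weight $\nu$. Pieri's rule gives $\nu_1\geq D$. Every weight of $\cS$ has first coordinate less than $2k$. Hence $H=x_1^aH'$ with $a\geq D-2k\geq2k$ and $H'|_{x_1=0}\neq0$. The coefficient of $x_1^{a-2k}$ in $\Delta^kH$ is
\[
\frac{a!}{(a-2k)!}\,y_{11}^k\,H'|_{x_1=0}\neq0,
\]
a contradiction.
\end{proof}

\begin{proposition}\label{prop:lower}
Fix $b$. For all large $w$ there is $\mathbf T$ with $\brk_S(p_{\mathbf T})\geq(k/3300)^mE$.
\end{proposition}
\begin{proof}
Let $r$ be the maximum of $\brk_S(p_{\mathbf T})$ over all $\mathbf T$. Project sums of powers onto the multidegree of $p_{\mathbf T}$. This shows that the image of $f\colon\mathbf T\mapsto p_{\mathbf T}$ lies in the closure of the image of the map $g$ that parametrizes sums of $r$ terms
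\[
\zeta(z)\prod_{s=1}^m\eta_s(y_s)^k\,\xi_s(x_s)^{D_s-2k},
\]
where $\zeta,\eta_s,\xi_s$ are linear forms. We apply Lemma \ref{lem:osc} with $A=\cS_1\cdots\cS_m$, where $\cS_s\subseteq\CC[y_s]_\mu$ is a copy of $\cS$. Write $P=\dim\CC[y]_\mu$.

The map $f$ is multilinear in $T_1,\ldots,T_m$. Its $m$-th osculating space at any point therefore contains the span of its image, which is
\[
\CC[z]_1\otimes\Delta^kL_1\otimes\cdots\otimes\Delta^kL_m .
\]
Since $\Delta$ is $\CC[y]$-linear, Lemma \ref{lem:shift} gives, at every point,
\begin{equation}\label{eq:low}
\dim A\cdot\Osc^m(f,\mathbf T)\geq\prod_{s=1}^m\Big(kb\cdot\frac P2\cdot\dim L_s\Big)=\Big(\frac{kPw^2}2\Big)^mE .
\end{equation}

The derivatives of order at most $m$ of one term of $g$ lie in the sum of the spaces
\[
\CC[z]_{a_0}\,\zeta^{1-a_0}\prod_{s=1}^m\CC[y_s]_{a_s}\,\eta_s^{k-a_s}\,\CC[x_s]_{a'_s}\,\xi_s^{D_s-2k-a'_s},
\]
with $a_0\leq1$ and $a_0+\sum_s(a_s+a'_s)\leq m$. After multiplication by $A$, such a space has dimension at most
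\[
\dim\CC[z]_{a_0}\prod_{s=1}^m\dim\CC[y]_{\mu+a_s}\dim\CC[x]_{a'_s}.
\]
As $w\to\infty$, the number of $z$-variables is constant, $\dim\CC[x]_1=10kw$, and $\dim\CC[y]_1\sim50k^2w^2=400\mu w^2$. So the last product is $o(P^mw^{2m})$ unless $a_1+\cdots+a_m=m$. There are $\binom{2m-1}m\leq4^m$ such tuples, and for each of them the product is at most $(1+o(1))(400Pw^2)^m$. Different terms of $g$ have disjoint sets of parameters. Hence, uniformly in $t'$,
\[
\dim A\cdot\Osc^m(g,t')\leq(1+o(1))\,r\,(1600Pw^2)^m .
\]
Lemma \ref{lem:osc} and \eqref{eq:low} now give $r\geq(1-o(1))(k/3200)^mE$.
\end{proof}

\section{A nonsymmetric border decomposition}\label{sec:upper}

Brockett and Dobkin \cite{BD76} showed that $M_{\langle N,h,N\rangle}$ has rank $N^2+o(N^2)$ for fixed $h$. We need a multilinear version of this fact for border rank, and we derive it from Theorem \ref{thm:sch}. Let $e_1,\ldots,e_h$ be the standard basis of $\CC^h$.

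\begin{lemma}\label{lem:equality}
For all $h,p$ there is a nonzero vector space $V$ such that, for $2\leq q\leq p$, the multilinear map $Q\colon(\CC^h\otimes V)^{\times q}\to V^{\otimes q}$ given by
\[
Q(e_{\pi_1}\otimes v_1,\ldots,e_{\pi_q}\otimes v_q)=
\begin{cases}v_1\otimes\cdots\otimes v_q&\text{if }\pi_1=\cdots=\pi_q,\\0&\text{otherwise}\end{cases}
\]
has border rank at most $2(\dim V)^q$ as a tensor of order $q+1$.
\end{lemma}
\begin{proof}
The $t$-th Kronecker power of the tensor in Theorem \ref{thm:sch} is the direct sum, over $0\leq i\leq t$, of $\binom ti$ copies of $M_{\langle3^{t-i},4^i,3^{t-i}\rangle}$. For $i\geq1$, block multiplication shows that $9^i$ such copies restrict to $M_{\langle3^t,4,3^t\rangle}$. Therefore $9^t$ copies of the Kronecker power restrict to $c=10^t-9^t$ copies of $M_{\langle3^t,4,3^t\rangle}$. In turn, $c^2$ copies of the latter restrict to $M_{\langle3^tc,4,3^tc\rangle}$. Thus
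\[
\brk(M_{\langle3^tc,4,3^tc\rangle})\leq90^tc=\frac{(3^tc)^2}{1-0.9^t}.
\]
Take the $h$-th Kronecker power and let $t$ be large. We obtain $N$ with $\brk(M_{\langle N,h,N\rangle})\leq2^{1/p}N^2$.

The bilinear map $M_{\langle N,h,N\rangle}$ sends $(e_\pi\otimes v,e_{\pi'}\otimes v')$ to $v\otimes v'$ if $\pi=\pi'$, and to zero otherwise. Put $V=\CC^N\otimes\CC^N$ and arrange the $q$ arguments of $Q$ in a cycle. Map each argument $e_\pi\otimes v\otimes v'$ to $(e_\pi\otimes v)\otimes(e_\pi\otimes v')$, and apply $M_{\langle N,h,N\rangle}$ along each of the $q$ edges. The result is $Q$, so $\brk(Q)\leq(2^{1/p}N^2)^q$.
\end{proof}

For the next two statements, fix the following data:
\begin{itemize}
\item a colouring $\chi\colon[d]\to[m]$;
\item a finite set $I=I_1\sqcup\cdots\sqcup I_m$ with $2\leq|I_s|\leq p$;
\item nonzero vector spaces $V_a$ for $a\in I$, with the notation $V_A=\bigotimes_{a\in A}V_a$;
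\item linear maps $\delta_j\colon U\to(V_{I_{\chi(j)}})^*$ for $j\in[d]$.
\end{itemize}

\begin{definition}[\textbf{Patterns and terms}]
A \emph{pattern} is a tuple $R=(R_1,\ldots,R_d)$ of disjoint sets with union $I$, such that for each $s\in[m]$ there is exactly one index $j_s$ with $\chi(j_s)=s$ and $R_{j_s}=\emptyset$. It is \emph{linked} if some $R_j$ meets every $I_s$. Given linear maps $\psi_j\colon U\to V_{R_j}$ for the $j$ with $R_j\neq\emptyset$, the corresponding \emph{term} is the tensor
\[
[R,\psi](u_1,\ldots,u_d)=\Big\langle\bigotimes_{s=1}^m\delta_{j_s}(u_{j_s}),\ \bigotimes_{R_j\neq\emptyset}\psi_j(u_j)\Big\rangle .
\]
\end{definition}

\begin{lemma}\label{lem:allpatterns}
Let $\psi_{j,A}\colon U\to V_A$ be linear maps, for $j\in[d]$ and $\emptyset\neq A\subseteq I$. The sum of $[R,(\psi_{j,R_j})_j]$ over all patterns $R$ has border rank at most $2^m\prod_{a\in I}(1+\dim V_a)$.
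\end{lemma}
\begin{proof}
Choose dual bases $v_{a,i}$ and $v^*_{a,i}$ of $V_a$ and $V_a^*$, with $1\leq i\leq\dim V_a$. Put $v_{a,0}=-\sum_{i\geq1}v_{a,i}$ and $v^*_{a,0}=0$. For $\mathbf i\in\prod_a\{0,\ldots,\dim V_a\}$, define linear forms on $U$ by
\[
\theta_{j,\mathbf i}(u)=\sum_{A\neq\emptyset}\varepsilon^{|A|}\Big\langle\bigotimes_{a\in A}v^*_{a,i_a},\psi_{j,A}(u)\Big\rangle,\qquad
\eta_{j,\mathbf i}(u)=\Big\langle\delta_j(u),\bigotimes_{a\in I_{\chi(j)}}v_{a,i_a}\Big\rangle .
\]
By Lemma \ref{lem:diff}, the coefficient of $t_1\cdots t_m$ in
\[
\sum_{\mathbf i}\prod_{j=1}^d\big(\theta_{j,\mathbf i}(u_j)+t_{\chi(j)}\eta_{j,\mathbf i}(u_j)\big)
\]
satisfies the stated bound for each $\varepsilon$.

Expand this coefficient. A summand is given by one index $j_s$ of each colour and a nonempty set $A_j$ for every other $j$. If some $a\in I$ lies in no $A_j$, the sum over $i_a$ vanishes, because $\sum_{i\geq0}v_{a,i}=0$. Otherwise the exponent of $\varepsilon$ is $\sum_j|A_j|\geq|I|$. Equality holds exactly when the $A_j$ define a pattern, and then the sum over $\mathbf i$ is $\varepsilon^{|I|}$ times the term of this pattern. Divide by $\varepsilon^{|I|}$ and let $\varepsilon\to0$.
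\end{proof}

In Lemma \ref{lem:allpatterns}, the map used in factor $j$ depends only on $j$ and $R_j$. We now remove this constraint. The bound that we obtain does not depend on the number of terms.

\begin{proposition}\label{prop:terms}
For all $h,p$ there is $N$ with the following property. If $N$ divides every $\dim V_a$, then any sum of at most $h$ terms with linked patterns has border rank at most $11^m\dim V_I$.
\end{proposition}
\begin{proof}
Take $V$ from Lemma \ref{lem:equality} and put $N=p\dim V$. Write $V_a=V'_a\otimes V$, so that $\dim V'_a\geq p$. Let the terms be $[R^\pi,\psi^\pi]$, with distinct labels $\pi\in[h]$. Their patterns need not be distinct. Define
\[
\widetilde\psi_{j,A}=\sum_{\pi\,:\,R^\pi_j=A}e_\pi^{\otimes A}\otimes\psi^\pi_j\ \colon\ U\longrightarrow V'_A\otimes(\CC^h\otimes V)^{\otimes A}.
\]
For linear maps $Q_s\colon(\CC^h\otimes V)^{\otimes I_s}\to V^{\otimes I_s}$, let $\Psi(Q_1,\ldots,Q_m)$ be the tensor
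\[
\sum_R\Big\langle\bigotimes_s\delta_{j_s}(u_{j_s}),\ (\mathrm{id}_{V'_I}\otimes Q_1\otimes\cdots\otimes Q_m)\Big(\bigotimes_{R_j\neq\emptyset}\widetilde\psi_{j,R_j}(u_j)\Big)\Big\rangle,
\]
where the sum is over all patterns. It is multilinear in $Q_1,\ldots,Q_m$.

Suppose first that every $Q_s$ is decomposable as a tensor of order $|I_s|+1$. Contract its output vector with the maps $\delta_j$ of colour $s$, and its input functionals with the maps $\widetilde\psi_{j,A}$. Then $\Psi$ has the form treated in Lemma \ref{lem:allpatterns}, for the spaces $V'_a$. By multilinearity and continuity, arbitrary $Q_s$ satisfy
\begin{equation}\label{eq:psi}
\brk(\Psi(Q_1,\ldots,Q_m))\leq2^m\prod_{a\in I}(1+\dim V'_a)\prod_{s=1}^m\brk(Q_s).
\end{equation}
Now let the $Q_s$ be the maps of Lemma \ref{lem:equality}. Since $(1+1/p)^p<11/4$, the right side of \eqref{eq:psi} is at most $11^m\dim V_I$.

We claim that $\Psi=\sum_\pi[R^\pi,\psi^\pi]$ for this choice. A summand in the expansion of $\Psi$ is given by a pattern $R$ and, for each $j$ with $R_j\neq\emptyset$, a label $\pi_j$ with $R_j^{\pi_j}=R_j$. Give the elements of $R_j$ the label $\pi_j$. The summand vanishes unless the label is constant on each $I_s$. Assume that it is, and let $\pi$ be the label on $I_1$.

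Choose $j$ such that $R_j^\pi$ meets every $I_s$, and take $a\in R_j^\pi\cap I_1$. The index $j'$ with $a\in R_{j'}$ has label $\pi$. So $a\in R^\pi_{j'}$, which forces $j'=j$. Thus $R_j=R_j^\pi$ meets every $I_s$ and has label $\pi$. All labels therefore equal $\pi$, and $R=R^\pi$. This summand is $[R^\pi,\psi^\pi]$, as claimed.
\end{proof}

We return to the family $F_{\mathbf T}$. The proof below uses erasure coding, as in \cite{Rab89}, and the colour coding method of \cite{AYZ95}.

\begin{proposition}\label{prop:upper}
There is $N$, depending only on $m$ and $D_1,\ldots,D_m$, such that if $N$ divides $b$ and $w$, then $\brk(F_{\mathbf T})\leq d(11m)^mE$ for every $\mathbf T$.
\end{proposition}
\begin{proof}
Denote the components of the argument $u_j$ by $z^{(j)},y_s^{(j)},x_s^{(j)}$. Up to a nonzero scalar, $F_{\mathbf T}$ is the sum of the tensors
\begin{equation}\label{eq:summand}
\Big\langle T_1\otimes\cdots\otimes T_m,\ z^{(j_0)}\otimes\bigotimes_{s=1}^m\Big(\prod_{j\in Y_s}y_s^{(j)}\prod_{j\in X_s}x_s^{(j)}\Big)\Big\rangle
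\end{equation}
over the ordered partitions $[d]=\{j_0\}\sqcup\bigsqcup_s(Y_s\sqcup X_s)$ with $|Y_s|=k$ and $|X_s|=D_s-2k$. We expand \eqref{eq:summand} in two steps.

First, choose $c_1,\ldots,c_d\in\CC^k$ such that any $k$ of them form a basis. For $|Y|=k$, let $(\gamma_j^Y)_{j\in Y}$ be the basis dual to $(c_j)_{j\in Y}$. Substitute
\[
z^{(j_0)}=\sum_{j_1\in Y_1,\ldots,j_m\in Y_m}(c_{j_1}\otimes\cdots\otimes c_{j_m})\otimes(\gamma_{j_1}^{Y_1}\otimes\cdots\otimes\gamma_{j_m}^{Y_m})(z^{(j_0)}).
\]
The last factor is a contraction, with values in $(\CC^b)^{\otimes m}$.

Second, decompose $y_s^{(j)}$ for $j\in Y_s\setminus\{j_s\}$, and $x_s^{(j)}$ for $j\in X_s$, into multigraded components. By the definition of $L_s$, a choice of components contributes only if, for each $s$, they lie in spaces $W_{A_j}$ with the sets $A_j\subset[10k]$ pairwise disjoint. The union $J_s$ of these sets has $D_s-2$ elements. This writes $F_{\mathbf T}$ as a sum of $h$ \emph{pieces}, where $h$ does not depend on $b$ or $w$.

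There is a family of at most $dm^m$ colourings $\chi\colon[d]\to[m]$ such that every tuple $(j_1,\ldots,j_m)$ of distinct indices has $\chi(j_s)=s$ for all $s$, for some $\chi$ in the family. Indeed, $dm^m$ independent random colourings fail with probability at most $d^m\mathrm e^{-d}$, which is less than $1$ since $d>3\cdot10^5m^2$. Assign such a colouring to each piece, and group the pieces according to $(\chi,J_1,\ldots,J_m)$.

Fix a group. Put $I_s=\{s\}\times(J_s\cup\{0\})$, with $V_{(s,a)}=W_a$ for $a\in J_s$ and $V_{(s,0)}=\CC^b$. For $j$ of colour $s$, define
\[
\delta_j(u)(v\otimes v')=T_s(c_j\otimes v\otimes y_sv')\qquad(v\in\CC^b,\ v'\in W_{J_s}),
\]
where $y_s$ is the component of $u$. These maps depend only on the group. Every piece in the group is a term $[R,\psi]$, as follows:
\begin{itemize}
\item $R_{j_s}=\emptyset$ for $s\in[m]$;
\item $R_{j_0}=\{(1,0),\ldots,(m,0)\}$ and $\psi_{j_0}(u)=(\gamma_{j_1}^{Y_1}\otimes\cdots\otimes\gamma_{j_m}^{Y_m})(z)$;
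\item for the other $j\in Y_s\cup X_s$, $R_j=\{s\}\times A_j$, and $\psi_j(u)$ is the $W_{A_j}$-component of $y_s$ or $x_s$, respectively.
\end{itemize}
The set $R_{j_0}$ shows that the pattern is linked. Take $N$ from Proposition \ref{prop:terms} with $p=5k$. Each group then has border rank at most $11^m\prod_sbw^{D_s-2}$. There are at most $dm^m\prod_s\binom{10k}{D_s-2}$ groups, and $\binom{10k}{D_s-2}\leq\binom{10k}{D_s}$ because $D_s\leq5k$.
\end{proof}

\section{Direct summands of minimal border rank tensors}\label{sec:summand}

In this section $d\geq3$ is arbitrary, and the notation of \S\ref{sec:notation} is not in force. We first make any form a direct summand of a form of minimal symmetric border rank. A nonsymmetric degeneration of that summand will then finish the proof.

\begin{lemma}\label{lem:group}
There are a cyclic group $\Gamma$ of order $M<2d^2$ and a nonempty set $\Omega\subset\Gamma$ with the following properties, where repeated summands are allowed:
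\begin{enumerate}
\item[(i)] for $1\leq l\leq d$, no sum of $l$ elements of $\Omega$ is zero;
\item[(ii)] every element outside $\{0\}\cup(-\Omega)$ is a sum of exactly $d-1$ elements of $\Omega$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $K=\lceil d/2\rceil\geq2$. Let $(\kappa_i)$ be the sequence $(K,2,K,2)$ if $d$ is odd, and $(K,2,K,2,2)$ if $d$ is even. Then $\sum_i(\kappa_i-1)=d+1$ and $M=\prod_i\kappa_i-1<2d^2$. Put $\Gamma=\ZZ/M$, and let $\Omega$ consist of the place values $\omega_i=\kappa_1\cdots\kappa_{i-1}$. In $\Gamma$ we have $\kappa_i\omega_i=\omega_{i+1}$, with cyclic indices.

Replacing $\kappa_i$ copies of $\omega_i$ by $\omega_{i+1}$ shortens a sum and keeps it nonempty. So every nonempty sum reduces to the mixed radix expansion of an integer in $[M]$. It is zero in $\Gamma$ only if this integer is $M$, which has digit sum $d+1$. This proves (i).

The integers in $[M]$ with digit sum $d$ are the $M-\omega_i$. Hence an element as in (ii) is a sum of at most $d-1$ elements of $\Omega$. Choose such a sum of maximal length $l\geq1$, and suppose that $l\leq d-2$. Every element of $\Omega$ other than $\omega_2,\omega_4$ is twice its predecessor, so by maximality only $\omega_2$ and $\omega_4$ occur.

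Set one summand aside so that the others contain $\lfloor(l-1)/2\rfloor$ disjoint pairs of equal elements. Replace it by $K$ copies of its predecessor. Then replace $i=\max(0,K+l-d)$ of the pairs by one element each, using $\kappa_2=\kappa_4=2$. There are enough pairs, because
\[
l-\lfloor(l-1)/2\rfloor=\lfloor l/2\rfloor+1\leq\lfloor d/2\rfloor=d-K .
\]
The new sum has length $l+K-1-i=\min(l+K-1,d-1)>l$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:sym}
Let $1\leq\ell\leq\rho$. There is a concise form $g_1$ of degree $d$ in $M\rho-\ell$ variables such that $\brk_S(H\oplus g_1)\leq M\rho$ for every form $H$ of degree $d$ in $\ell$ variables with $\brk_S(H)\leq\rho$.
\end{proposition}
\begin{proof}
Put $\Omega_0=\Omega\cup\{0\}$, and write $[\gamma]$ for the basis elements of the group algebra of $\Gamma$. For $\gamma\notin\Omega_0$, let $P_\gamma$ be the coefficient of $[-\gamma]$ in $(\sum_{\omega\in\Omega_0}y_\omega[\omega])^{d-1}$. Let $q_\gamma$ and $q_{\gamma,\omega}$ be the restrictions of $P_\gamma$ and $\partial P_\gamma/\partial y_\omega$ to $y_0=0$. Define
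\[
g_1=d\sum_{\gamma\notin\Omega_0}\Big(q_\gamma\,x_\gamma+\sum_{\omega\in\Omega}q_{\gamma,\omega}\;x'_\gamma\cdot y'_\omega+\sum_{\omega\in\Omega_0}q_{\gamma,\omega}\;x''_\gamma\cdot y''_\omega\Big).
\]
Here $x_\gamma$ and $y_\omega$ $(\omega\in\Omega)$ are scalar variables, $x'_\gamma,y'_\omega\in\CC^{\ell-1}$, and $x''_\gamma,y''_\omega\in\CC^{\rho-\ell}$. There are $M\rho-\ell$ variables in total.

\emph{Conciseness.} The $q_\gamma$ are nonzero by Lemma \ref{lem:group}(ii), and no two share a monomial. So they are linearly independent. We also have
\begin{equation}\label{eq:indep}
\sum_{\omega\in\Omega_0}\lambda_\omega q_{\gamma,\omega}=0\ \text{ for all }\gamma\notin\Omega_0\quad\Longrightarrow\quad\lambda_\omega=0\ \text{ for all }\omega .
\end{equation}
Indeed, for $\omega\in\Omega_0$ the element $\gamma=-\omega-(d-2)\omega_1$ is not in $\Omega_0$, by Lemma \ref{lem:group}(i). For this $\gamma$, the sum in \eqref{eq:indep} equals $(d-1)\lambda_\omega$ at the point where $y_{\omega_1}=1$ and the other coordinates vanish.

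Suppose that the derivative of $g_1$ in a constant direction vanishes, and mark the components of this direction by dots. The part of the derivative that is free of $x,x',x''$ gives $\sum_\gamma\dot x_\gamma q_\gamma=0$ and
\[
\sum_\gamma\dot x'_\gamma q_{\gamma,\omega}=0,\qquad\sum_\gamma\dot x''_\gamma q_{\gamma,\omega}=0\qquad(\omega\in\Omega).
\]
By Euler's identity and the independence of the $q_\gamma$, all of $\dot x,\dot x',\dot x''$ vanish. Now apply \eqref{eq:indep} to the coefficients of $x_\gamma$, $x'_\gamma$ and $x''_\gamma$, in this order. It gives $\dot y=0$, $\dot y'=0$ and $\dot y''=0$.

\emph{The bound.} By semicontinuity, we may assume that $H=\sum_{i=1}^\rho\lambda_i^d$ for nonzero linear forms $\lambda_i$ spanning $(\CC^\ell)^*$. Choose $a_0\in\CC^\ell$ with all $\lambda_i(a_0)\neq0$. Give $R=\CC^\rho$ the coordinatewise product and the functional $\tau(v)=\sum_i\lambda_i(a_0)^dv_i$. The map $a\mapsto(\lambda_i(a)/\lambda_i(a_0))_i$ identifies $\CC^\ell$ with a subspace $L\subseteq R$ containing $1$, and $H(a)=\tau(a^d)$ for $a\in L$.

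Write $R=R_0\oplus R_1\oplus R_2$, with $R_0=\CC\cdot1$ and $R_0\oplus R_1=L$. Let $R=R^0\oplus R^1\oplus R^2$ be the dual decomposition for the nondegenerate pairing $\tau(vv')$. Using dual bases, regard $y_\omega,y'_\omega,y''_\omega$ as elements of $R_0,R_1,R_2$, and $x_\gamma,x'_\gamma,x''_\gamma$ as elements of $R^0,R^1,R^2$. The basis of $R_0$ is $1$.

For $v=\sum_\gamma v_\gamma[\gamma]\in R[\Gamma]$, let $\Theta(v)$ be the value of $\tau$ on the coefficient of $[0]$ in $v^d$. The algebra $R[\Gamma]$ is isomorphic to $\CC^{M\rho}$, so $\Theta$ is a sum of $M\rho$ powers. Substitute
\begin{align*}
v_0&=t^4a+t^5y''_0&&(a\in L),\\
v_\omega&=y_\omega+t^3y'_\omega+t^5y''_\omega&&(\omega\in\Omega),\\
v_\gamma&=t^{4d}x_\gamma+t^{4d-3}x'_\gamma+t^{4d-5}x''_\gamma&&(\gamma\notin\Omega_0).
\end{align*}
Sort the products in $\Theta(v)$ by their number of factors $v_\gamma$ with $\gamma\notin\Omega_0$. By Lemma \ref{lem:group}(i), the only product with no such factor is $\tau(v_0^d)=t^{4d}H(a)+O(t^{4d+1})$. Products with at least two such factors have order at least $8d-10>4d$. Products with exactly one add up to
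\[
d\sum_{\gamma\notin\Omega_0}\tau\Big(v_\gamma\Big(q_\gamma+t^3\sum_{\omega\in\Omega}q_{\gamma,\omega}y'_\omega+t^4q_{\gamma,0}\,a+t^5\sum_{\omega\in\Omega_0}q_{\gamma,\omega}y''_\omega+O(t^6)\Big)\Big).
\]
Since $R^1$ is orthogonal to $R_0$ and $R^2$ is orthogonal to $L$, this is $t^{4d}g_1+O(t^{4d+1})$. Hence $t^{-4d}\Theta(v)\to H\oplus g_1$ as $t\to0$.
\end{proof}

The next step uses the form
\[
g_2=d\,(x_1y_1^{d-1}+x_2y_2^{d-1}+z\,y_1^{d-2}y_2),
\]
which is concise in five variables. For $d=3$ it is the Perazzo cubic, the wild cubic of \cite{BB15}. Let $G_2$ be the direct sum of $(d-1)n$ copies of its symmetric tensor.

\begin{proposition}\label{prop:asym}
Let $T\in(\CC^n)^{\otimes d}$ be a sum of $r$ decomposable tensors. There is a form $H$ in $(5d-4)n$ variables with $\brk_S(H)\leq r+20dn$ whose symmetric tensor degenerates to $T\oplus G_2$.
\end{proposition}
\begin{proof}
Write $T(u_1,\ldots,u_d)=\sum_{i=1}^r\prod_j\lambda_{ij}(u_j)$. For $a=(a_1,\ldots,a_d)\in(\CC^n)^d$, let
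\[
\Phi(a)=\sum_{i=1}^r\big(\lambda_{i1}(a_1)+\cdots+\lambda_{id}(a_d)\big)^d .
\]
For each $(l,\nu)\in[d-1]\times[n]$, take new variables $x,y\in\CC^2$ and put
\[
\alpha'(a)=a_{l+1,\nu}-a_{l,\nu},\qquad\alpha(a)=a_{l,\nu}+\tfrac ld\,\alpha'(a).
\]
Let $A$ and $B$ be the symmetric tensors of $y_1^d+y_2^d$ and $y_1^{d-2}y_2$. A superscript $(j)$ marks the $j$-th argument of a tensor, and $y^{(\neq j)}$ is the list of the $y^{(i)}$ with $i\neq j$. Consider the symmetric tensor
\begin{equation}\label{eq:gadget}
\sum_jA(x^{(j)},y^{(\neq j)})+\sum_j\alpha(a^{(j)})B(y^{(\neq j)})+\sum_{i\neq j}\alpha'(a^{(j)})B(x^{(i)},y^{(\neq i,j)}).
\end{equation}
Its form is a linear combination of
\[
x_1y_1^{d-1},\quad x_2y_2^{d-1},\quad\alpha y_2y_1^{d-2},\quad\alpha'x_1y_2y_1^{d-3},\quad\alpha'x_2y_1^{d-2}.
\]
By Lemma \ref{lem:diff}, it has symmetric border rank at most $2+2+4+8+4=20$. Let $H$ be the sum of $\Phi$ and these $(d-1)n$ forms. It has $dn+4(d-1)n$ variables and satisfies the stated bound.

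We first change coordinates in a way that depends on the factor. For the pair $(l,\nu)$, let $\beta_j=l/d-1$ if $j\leq l$, and $\beta_j=l/d$ if $j>l$. Replace $x^{(j)}$ by $x^{(j)}+\beta_jy^{(j)}$. Since $\sum_j\beta_j=0$, the only effect on \eqref{eq:gadget} is to replace $\alpha(a^{(j)})$ by
\begin{equation}\label{eq:coord}
\alpha(a^{(j)})-\beta_j\alpha'(a^{(j)})=\begin{cases}a^{(j)}_{l,\nu}&\text{if }l<j,\\a^{(j)}_{l+1,\nu}&\text{if }l\geq j.\end{cases}
\end{equation}
Fix $j$ and let $(l,\nu)$ vary. Then \eqref{eq:coord} runs exactly once through the coordinates of the vectors $a^{(j)}_i$ with $i\neq j$. Call these coordinates $z^{(j)}_{l,\nu}$, and put $u_j=a^{(j)}_j$.

Now multiply all $x$- and $z$-variables by $t^{d-1}$ and all $y$-variables by $t^{-1}$, and let $t\to0$. The tensor of $\Phi$ tends to $T(u_1,\ldots,u_d)$. The third sum in \eqref{eq:gadget} is $O(t)$. The first two sums are unchanged by the scaling, and together they are the tensor of $g_2$ in the variables $x,y,z_{l,\nu}$. The limit is $T\oplus G_2$.
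\end{proof}

\begin{theorem}\label{thm:summand}
Let $d\geq3$ and $n,r\geq1$. There is a concise symmetric tensor $G\in(\CC^N)^{\otimes d}$ with $n+N\leq2d^2(r+20dn)$ such that $\brk(T\oplus G)\leq n+N$ for every $T\in(\CC^n)^{\otimes d}$ of border rank at most $r$. If $T$ is concise, then $T\oplus G$ has minimal border rank and $n+N\leq42d^3r$.
\end{theorem}
\begin{proof}
Put $\ell=(5d-4)n$ and $\rho=r+20dn$. Let $G_1$ be the tensor of the form $g_1$ in Proposition \ref{prop:sym}, and let $G=G_2\oplus G_1$. This tensor is concise, symmetric and independent of $T$. Its dimension $N$ satisfies $n+N=M\rho$.

By semicontinuity, we may assume that $T$ is a sum of $r$ decomposable tensors. Take $H$ from Proposition \ref{prop:asym}. The tensor of $H\oplus g_1$ has border rank at most $M\rho$ and degenerates to $T\oplus G$. This proves the bound. If $T$ is concise, then so is $T\oplus G$, and $n\leq r$.
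\end{proof}

\section{The gap at minimal border rank}\label{sec:main}

\begin{theorem}\label{thm:main}
For every sufficiently large $d$ there is $n_0(d)$ such that, for all $n\geq n_0(d)$, some concise symmetric tensor $F\in(\CC^n)^{\otimes d}$ satisfies
\[
\brk(F)=n\qquad\text{and}\qquad\brk_S(p_F)\geq2^{\sqrt d/700}\,n .
\]
\end{theorem}
\begin{proof}
Let $m$ be the least integer with $4\cdot10^5m^2\geq d-1$ and $m\geq1$, and put $k=10^5m$. For large $d$ we have $m\geq\sqrt d/700$ and $3km\leq d-1\leq4km$. So there are $D_1,\ldots,D_m$ as in \S\ref{sec:notation} that give this value of $d$.

Take $N$ from Proposition \ref{prop:upper}, set $b=N$, and let $w$ range over the multiples of $N$. The number $r(w)=d(11m)^mE$ is a constant times a power of $w$. Given a large $n$, choose the largest $w$ with $42d^3r(w)\leq n$. Since $r(w+N)/r(w)\to1$, we have $n\leq43d^3r(w)$. By Propositions \ref{prop:lower} and \ref{prop:upper}, there is $\mathbf T$ with $\brk(F_{\mathbf T})\leq r(w)$ and
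\[
\brk_S(p_{\mathbf T})\geq\Big(\frac k{36300\,m}\Big)^m\frac{r(w)}d\geq\frac{2.75^m}{43d^4}\,n\geq2^mn .
\]
The last inequality holds for large $d$.

Let $F'$ be the concise symmetric tensor induced by $F_{\mathbf T}$ on the quotient of $U$ by the vectors that contract it to zero. Theorem \ref{thm:summand} gives a concise symmetric tensor $F'\oplus G$ of minimal border rank and dimension at most $42d^3r(w)\leq n$. Add $d$-th powers of new variables until the dimension is $n$, and call the result $F$. It is concise and symmetric, and $\brk(F)=n$. The form $p_{\mathbf T}$ is obtained from $p_F$ by a linear substitution, so $\brk_S(p_F)\geq2^mn$.
\end{proof}

Let $C(d)$ be the supremum of $\brk_S(p_F)/\brk(F)$ over all nonzero symmetric tensors of order $d$. Let $C_{\min}(d)$ be the same supremum over the concise symmetric tensors of minimal border rank. Conjecture \ref{conj} asserts that $C_{\min}(d)=1$.

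\begin{corollary}
For all $d\geq3$, one has $C_{\min}(d)\leq C(d)\leq42d^3C_{\min}(d)$. For large $d$,
\[
2^{\sqrt d/700}\leq C_{\min}(d)\leq C(d)\leq2^{d-1}.
\]
\end{corollary}
\begin{proof}
In the definition of $C(d)$ we may assume that $F$ is concise. Theorem \ref{thm:summand} gives $G$ with $\brk_S(p_F)\leq\brk_S(p_{F\oplus G})\leq42d^3\brk(F)\,C_{\min}(d)$. The second statement follows from Theorem \ref{thm:main} and \eqref{eq:polar}.
\end{proof}

\begin{remark}
By \cite[\S5]{MV24}, the tensors of Theorem \ref{thm:main} are wild and are not sharp. The theorem shows that the conclusions proved there for tame and for sharp tensors do not extend to all minimal border rank tensors, even up to a factor polynomial in $d$.
\end{remark}

\begin{remark}\label{rem:barrier}
If $\brk(F)=n$, every catalecticant matrix of $p_F$ has rank at most $n$. The partial derivatives of $p_F$ of all orders then span a space of dimension at most $(d+1)n$. This dimension bounds the symmetric cactus rank \cite{BR13}. By \cite{Ga17}, lower bounds obtained from vector bundles on the Veronese variety, including Young flattenings, cannot exceed the cactus rank. So these methods cannot certify more than $(d+1)n$ for the forms of Theorem \ref{thm:main}. The argument of \S\ref{sec:lower} escapes this limitation because it treats a whole family of forms at once.
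\end{remark}

\end{document}
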